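\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mainresult}[theorem]{Main Result}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\RR{\mathbb R}
\def\TT{\mathbb T}
\def\ZZ{\mathbb Z}
\def\jj{\mathbf j}
\def\ve{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}

\title[The multilinear ball multiplier]{The multilinear ball multiplier and divergence of spherical products of Fourier series}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 42B15; Secondary: 42B08, 42B25.}
\keywords{Bilinear ball multiplier, local $L^2$ range, multivariable spectral multipliers, Besicovitch sets, divergence in measure.}

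\begin{document}

\begin{abstract}
Let $n\ge2$ and $m\ge2$. We show that the $m$-linear operator on $\RR^n$ whose symbol is the characteristic function of the unit ball of $\RR^{nm}$ satisfies no estimate with H\"older exponents, not even of restricted weak type. For $m=2$ this settles the local $L^2$ case of the bilinear ball multiplier problem. We also construct continuous functions $f,g$ on $\TT^n$ for which the spherical sums of the product of their Fourier series tend to infinity almost everywhere along a sequence of radii. In the plane we find the exact logarithmic growth of the dyadic pieces of the bilinear operator, away from the axes, for exponents between $2$ and $4$. The proofs treat the ball as a multivariable spectral multiplier on a product space.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

This paper solves the ball multiplier problem for multilinear operators in dimensions $n\ge2$. The answer is negative for every choice of exponents, and the failure is severe enough to cause almost everywhere divergence for continuous functions. Our point of view is that of multivariable spectral multipliers on product spaces. We start with the definitions and the history of the problem.

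Fix $m\ge2$, and let $L_l$ be the operator $-\Delta$ acting in the $l$th factor of $(\RR^n)^m$. A bounded Borel function $F$ on $[0,\infty)^m$ defines a spectral multiplier $F(\sqrt{L_1},\dots,\sqrt{L_m})$. Applying it to a tensor product of functions $f_l\in C_0^\infty(\RR^n)$ and restricting to the diagonal, we obtain
\begin{equation}\label{e1.1}
T_F(f_1,\dots,f_m)(x):=\frac1{(2\pi)^{nm}}\int_{\RR^{nm}}F(|\xi_1|,\dots,|\xi_m|)\prod_{l=1}^m\widehat{f_l}(\xi_l)e^{ix\cdot\xi_l}\,d\xi .
\end{equation}
When $F$ is the characteristic function of $\{\lambda_1^2+\dots+\lambda_m^2\le1\}$, we write $B$ for $T_F$.

The ball multiplier problem asks for which exponents satisfying
\begin{equation}\label{e1.2}
\frac1r=\frac1{p_1}+\dots+\frac1{p_m}
\end{equation}
the operator $B$ maps $L^{p_1}\times\dots\times L^{p_m}$ into $L^r$. Behind it lies a basic question about Fourier series on $\TT^n$: do the \emph{spherical products}
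\begin{equation}\label{e1.3}
S_R(f,g)(x):=\sum_{|k|^2+|k'|^2\le R^2}\widehat f(k)\,\widehat g(k')\,e^{i(k+k')\cdot x}
\end{equation}
converge to $fg$ as $R\to\infty$?

Earlier work falls into three groups.

\textbf{i)} C.~Fefferman \cite{F} proved that the linear ball multiplier in dimension $n\ge2$ is bounded only on $L^2$. His proof combines Besicovitch sets with a lemma of Y.~Meyer. For $m=2$ and $n=1$ the situation is different. Building on the work of Lacey and Thiele \cite{LT} on the bilinear Hilbert transform, Grafakos and Li \cite{GL} showed that $B$ is bounded in the \emph{local $L^2$ range} $2\le p_1,p_2,r'<\infty$.

\textbf{ii)} For $m=2$ and $n\ge2$, Diestel and Grafakos \cite{DG} adapted Fefferman's argument and showed that $B$ is unbounded when exactly one of $p_1,p_2,r'$ is less than $2$. Grafakos and Reguera \cite{GR} and Gautam \cite{Ga} extended this to other curved domains. These counterexamples all lie outside the local $L^2$ range. To our knowledge, neither boundedness nor unboundedness of $B$ was known at any point inside that range.

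\textbf{iii)} Much more is known for the bilinear Bochner--Riesz means, with symbol $(1-|\xi_1|^2-|\xi_2|^2)_+^\alpha$ and $\alpha>0$. Bernicot, Grafakos, Song and Yan \cite{BGSY} proved that they map $L^2\times L^2$ into $L^1$ for every $\alpha>0$. Jeong, Lee and Vargas \cite{JLV} treated other exponents by means of square functions. Jotsaroop and Shrivastava \cite{JS} proved maximal estimates, which give almost everywhere convergence on $L^2(\RR^n)\times L^2(\RR^n)$ for every $\alpha>0$. For recent work see \cite{CS,GG}.

Our approach has a parallel in the paper of Chen, Duong, Li, Ward and Yan \cite{CDLWY} on Marcinkiewicz-type multipliers $F(L_1,L_2)$. Those authors obtain two-parameter restriction type estimates by applying a one-parameter estimate in each factor and recombining the pieces through orthogonality \cite[Lemma~5.1]{CDLWY}. They locate the kernel by writing the multiplier as a superposition of waves that travel separately in the two factors \cite[Lemma~5.4]{CDLWY}. We also work factor by factor, for lower bounds as well as upper bounds. The boundary of the ball contains a product of $m$ spheres, and on this product the directions of the $m$ waves can be chosen independently. A one-parameter Besicovitch construction can therefore be applied in every factor at once, and its effects multiply.

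Our main results are the following. The first two are special cases of Theorems~\ref{th4.2} and~\ref{th4.3}, and the third is contained in Theorem~\ref{th4.4}.

\begin{mainresult}\label{main1}
Let $n\ge2$ and $m\ge2$. For every $\Lambda\ge1$ there exist a compact set $E\subset\RR^n$ and functions $f_1,\dots,f_m\in C_0^\infty(\RR^n)$ with $|f_l|\le\chi_E$ such that
\[
\big|\{x:\ |B(f_1,\dots,f_m)(x)|>\Lambda\}\big|>\Lambda|E| .
\]
Consequently there are no exponents $0<p_1,\dots,p_m,r\le\infty$ satisfying \eqref{e1.2} for which $B$ maps $L^{p_1}\times\dots\times L^{p_m}$ into $L^{r,\infty}$.
\end{mainresult}

\begin{mainresult}\label{main2}
Let $n\ge2$. There exist continuous functions $f,g$ on $\TT^n$ and radii $R_s\to\infty$ such that
\[
\lim_{s\to\infty}|S_{R_s}(f,g)(x)|=\infty\qquad\text{for almost every }x\in\TT^n .
\]
The pairs $(f,g)$ with this property form a residual subset of $C(\TT^n)\times C(\TT^n)$.
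\end{mainresult}

For the third result, fix $\eta\in C_0^\infty(0,\infty)$ with $\eta(2^{-1/2})\ne0$ and a nonzero $\psi\in C_0^\infty(\RR)$, and set
\begin{equation}\label{e1.4}
F_\delta(\lambda_1,\lambda_2):=\eta(\lambda_1)\eta(\lambda_2)\,\psi\Big(\frac{1-\lambda_1^2-\lambda_2^2}{\delta}\Big).
\end{equation}

\begin{mainresult}\label{main3}
Let $n=m=2$ and $2\le p_1,p_2\le4$, and let $r$ be given by \eqref{e1.2}. For all small $\delta>0$, the norm of $T_{F_\delta}$ from $L^{p_1}\times L^{p_2}$ to $L^r$ is comparable to $(\log(1/\delta))^{1-1/r}$.
\end{mainresult}

\begin{remark}
In contrast with Fefferman's theorem, no exponent survives in Main Result~\ref{main1}. Even the weak-type estimate from $L^2\times L^2$ to $L^{1,\infty}$ fails. Main Result~\ref{main2} shows that spherical products of continuous functions need not converge in measure, although the spherical partial sums of each factor converge in $L^2$.
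\end{remark}

\begin{remark}
The proofs depend on the product structure of the symbol. They cover every bounded $C^1$ domain that is invariant under separate rotations of $\xi_1,\dots,\xi_m$. They say nothing about a domain such as $|\xi_1|^2+|\xi_2|^2+|\xi_1+\xi_2|^2<1$.
\end{remark}

Two steps go beyond the earlier counterexamples. Suppose that wave packets start in disjoint positions, and that $U$ of them overlap after travelling a distance $t$.

First, the earlier arguments pair each packet of $f$ with one packet of $g$, which produces an output of size $U^{1/2}/t$. We keep all $U^2$ pairs and obtain $U/t$. The randomization with two indices is the one behind the Marcinkiewicz--Zygmund inequality of Grafakos and Martell \cite{GM}. The point is that every pair of frequencies lies on the boundary of the ball. This step alone rules out the local $L^2$ range.

Second, the function $U/t$ has the same integral over every dyadic range of $t$. We construct a Besicovitch set whose compression increases with $t$ at just the rate that makes $U$ comparable to $\Lambda t$. The output then has size $\Lambda$ on as many dyadic ranges as we like. The set is a variant of the one used by Keich \cite{K}, and we control its overlap by C\'ordoba's $L^2$ argument \cite{Co}.

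Section~\ref{sec:prelim} fixes notation and collects three tools, and Section~\ref{sec:besicovitch} constructs the Besicovitch sets. The general theorems are stated in Section~\ref{sec:theorems}, together with examples. Section~\ref{sec:estimates} contains the estimates on which they rest, and Section~\ref{sec:proofs} completes the proofs. Section~\ref{sec:applications} gives applications to squares of Fourier series and to paraproducts with sharp cutoffs.

The letters $c$ and $C$ stand for positive constants that may change from line to line. They may depend on $n$, $m$, the exponents and the fixed cutoff functions.

\section{Notation and preliminary results}\label{sec:prelim}

On $\RR^n$ we put $\widehat f(\xi)=\int f(x)e^{-ix\cdot\xi}\,dx$. On $\TT^n=\RR^n/2\pi\ZZ^n$, Fourier coefficients and the measure $|\cdot|$ of sets refer to normalized Lebesgue measure. We write $\jj=(j_1,\dots,j_m)$ for multi-indices, and $M(D)$ for the linear Fourier multiplier with symbol $M$.

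\subsection{Random multilinear forms}
We need the following case of a theorem of Carbery and Wright \cite[Theorem~8]{CW}. If $Y$ is a nonzero real polynomial of degree at most $m$ in independent random variables that are uniformly distributed on $[-1,1]$, then
\begin{equation}\label{e2.1}
\mathbb P\big(|Y|\le\ve(\mathbb E|Y|^2)^{1/2}\big)\le C\ve^{1/m},\qquad\ve>0,
\end{equation}
where $C$ depends only on $m$. The same holds for complex $Y$, as one sees by passing to the real or imaginary part.

\begin{lemma}\label{le2.1}
Let $T$ be a complex-valued $m$-linear form, and let $h_l$ and $g_{l,j}$ be vectors, where $1\le l\le m$ and $j$ runs over a finite set. Let $u_{l,j}$ be independent and uniformly distributed on $[-1,1]$. Put
\[
X:=T\Big(h_1+\sum_ju_{1,j}g_{1,j},\dots,h_m+\sum_ju_{m,j}g_{m,j}\Big),\qquad
\Sigma^2:=\sum_{\jj}|T(g_{1,j_1},\dots,g_{m,j_m})|^2 .
\]
If $\Sigma>0$, then $\mathbb P(|X|\le\ve\Sigma)\le C\ve^{1/m}$ for all $\ve>0$.
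\end{lemma}

\begin{proof}
The monomials $\prod_{l\in I}u_{l,j_l}$, with $I\subset\{1,\dots,m\}$, are mutually orthogonal. Keeping those of degree $m$ gives $\mathbb E|X|^2\ge3^{-m}\Sigma^2$. Now apply \eqref{e2.1}.
\end{proof}

\subsection{Packing by homothetic copies}
The next lemma is the exhaustion used in Bohr's construction for the strong differentiation of integrals; see \cite{Sa}.

\begin{lemma}\label{le2.2}
Let $Z\subset\RR^n$ be compact with $|Z|>0$, and let $\rho_0,\ve>0$. There are finitely many pairwise disjoint sets $x_\gamma+\rho_\gamma Z\subset(0,2\pi)^n$, with $0<\rho_\gamma<\rho_0$, that cover all but a proportion $\ve$ of the cube.
\end{lemma}

\begin{proof}
Let $Q_0$ be a closed cube containing $Z$, and put $\theta=|Z|/|Q_0|$. A bounded open set $O$ contains finitely many disjoint closed cubes, as small as we please, of total measure at least $|O|/2$. Map $Q_0$ onto each of them by a homothety, and remove the images of $Z$. What remains is open and has measure at most $(1-\theta/2)|O|$. Start with $O=(0,2\pi)^n$ and iterate.
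\end{proof}

\subsection{A Plancherel type estimate}
This subsection is needed only for the upper bound in Main Result~\ref{main3}. For an invertible $2\times2$ matrix $V$, put
\[
\Omega_V(y):=|\det V|\,(1+|V^{\mathsf T}y|)^{-4},\qquad y\in\RR^2 .
\]

\begin{lemma}\label{le2.3}
Let $\{M_\mu\}$ be a finite family of smooth functions on $\RR^2$, and let $\xi_0\in\RR^2$. Suppose that the functions $u\mapsto M_\mu(\xi_0+Vu)$ have $C^2$ norms at most $C_0$ and supports of measure at most $C_0$, and that no point lies in more than $C_0$ of the supports. Then
\[
\sum_\mu|M_\mu(D)h|^2\le C\,\Omega_V*|h|^2,
\]
where $C$ depends only on $C_0$.
\end{lemma}

\begin{proof}
Let $\sum|c_\mu|^2=1$ and $M=\sum c_\mu M_\mu$. The function $u\mapsto M(\xi_0+Vu)$ has $W^{2,2}$ norm at most $C$. By Plancherel's theorem, the convolution kernel $\mathcal K$ of $M(D)$ satisfies $\int|\mathcal K|^2\Omega_V^{-1}\le C$. The Cauchy--Schwarz inequality gives $|M(D)h|^2\le C\,\Omega_V*|h|^2$. Take the supremum over $(c_\mu)$ at each point.
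\end{proof}

We also recall C\'ordoba's theorem \cite{Co}. For fixed $a>0$ and $N\ge2$, the maximal operator over all $a\times Na$ rectangles in $\RR^2$, with arbitrary orientation, has norm at most $C(\log N)^{1/2}$ on $L^2$.

\section{Besicovitch sets with prescribed compression}\label{sec:besicovitch}

Let $1\le t_0<t_1<\dots<t_{K-1}$ and $N=2^K$. For an integer $0\le j<N$ with binary expansion $j=\sum_d\epsilon_d2^d$, consider the line
\[
y_j(t):=\sum_{d=0}^{K-1}\epsilon_d\,2^d\,(t-t_d),
\]
which has slope $j$. Define
\[
P_j:=\{(t,y):|y-y_j(t)|<1/8\},\qquad U:=\sum_{j=0}^{N-1}\chi_{P_j}.
\]
Note that $\int U(t,y)\,dy=N/4$ for every $t$.

\begin{lemma}\label{le3.1}
The following statements hold.
\begin{itemize}
\item[(i)] If $d$ is the highest digit in which $j$ and $j'$ differ, and $t\le t_d/2$, then $|y_j(t)-y_{j'}(t)|\ge1/2$.
\item[(ii)] Suppose that $t_e\le t\le t_{e+1}$, and that $t_{e+1}-t_d\le(e+1-d)\Delta$ for all $d\le e$. Then
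\[
|\{y:U(t,y)>0\}|\le N\,(2^{-e-3}+2\Delta).
\]
\item[(iii)] Let $T>0$, and let $\nu$ be the number of indices $d$ with $t_d<4T$. Then
\[
\int_T^{2T}\!\!\int_\RR U^2\,dy\,dt\le\frac{NT}4+\frac{N\nu}8 .
\]
\end{itemize}
\end{lemma}

\begin{proof}
(i) For $d'<d$ and $t\le t_d/2$ we have $|t-t_{d'}|\le t_d-t$. Hence
\[
|y_j(t)-y_{j'}(t)|\ge(t_d-t)\Big(2^d-\sum_{d'<d}2^{d'}\Big)=t_d-t\ge\frac12 .
\]

(ii) There are $2^{K-e-1}$ choices for the digits with $d>e$. Once they are fixed, $y_j(t)$ ranges over an interval of length
\[
\sum_{d\le e}2^d(t-t_d)\le\Delta\sum_{d\le e}2^d(e+1-d)\le2^{e+2}\Delta .
\]
So the set in question is covered by $2^{K-e-1}$ intervals of length $1/4+2^{e+2}\Delta$.

(iii) Suppose that $j\ne j'$ and that $P_j$ meets $P_{j'}$ at a time $t\le2T$. By (i), the highest digit $d$ in which they differ satisfies $t_d<4T$. Thus $|j-j'|<2^\nu$. The area of $P_j\cap P_{j'}$ is $1/(16|j-j'|)$, so these pairs contribute at most $\frac N8\sum_{1\le s<2^\nu}s^{-1}\le N\nu/8$. The pairs with $j=j'$ contribute $NT/4$.
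\end{proof}

We use two choices of the times $t_d$. The second is essentially that of \cite{K}.

\begin{prop}\label{prop3.2}
\begin{itemize}
\item[(i)] Let $\Lambda\ge1$, $J\in\mathbb N$ and $t_d=\sqrt{1+d/\Lambda}$, and take $K$ so large that $t_{K-1}\ge2^{J+1}$. Then the set
\[
A_0:=\{(t,y):\ 2<t<2^{J+1},\ U(t,y)>\Lambda t/48\}
\]
has area at least $JN/(192\Lambda)$.
\item[(ii)] Let $K\ge4$ and $t_d=1+d/K$. Then $|\{y:U(t,y)>0\}|\le3N/K$ for $5/4\le t\le3/2$.
\end{itemize}
\end{prop}

\begin{proof}
(i) Let $2\le t\le2^{J+1}$, and choose $e$ with $t_e\le t\le t_{e+1}$. For $d\le e$,
\[
t_{e+1}-t_d=\frac{e+1-d}{\Lambda(t_{e+1}+t_d)}\le\frac{e+1-d}{\Lambda t}.
\]
Also $e+1\ge\Lambda(t^2-1)\ge\Lambda t$, so that $2^{-e-3}\le1/(\Lambda t)$. Lemma~\ref{le3.1}(ii) now gives
\begin{equation}\label{e3.1}
|\{y:U(t,y)>0\}|\le\frac{3N}{\Lambda t}.
\end{equation}

Fix $T\in\{2,4,\dots,2^J\}$ and work in the strip $T<t<2T$. There the integral of $U$ equals $NT/4$, and by \eqref{e3.1} the set where $U>0$ has area at most $3N/\Lambda$. Let $A_T$ be the part of the strip where $U>\Lambda T/24$. The rest of the strip contributes at most $NT/8$ to the integral, so $\iint_{A_T}U\ge NT/8$.

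In Lemma~\ref{le3.1}(iii) we have $\nu\le16\Lambda T^2$. Hence the integral of $U^2$ over the strip is at most $3N\Lambda T^2$, and the Cauchy--Schwarz inequality yields
\[
|A_T|\ge\frac{(NT/8)^2}{3N\Lambda T^2}=\frac N{192\Lambda}.
\]
The $J$ sets $A_T$ are disjoint and contained in $A_0$.

(ii) Apply Lemma~\ref{le3.1}(ii) with $\Delta=1/K$. Since $e+1\ge K/4$, we have $2^{-e-3}\le1/K$.
\end{proof}

Next we attach a bump function to each line. Write $x=(x_1,x_2,x')\in\RR\times\RR\times\RR^{n-2}$. Fix functions $\phi\in C_0^\infty(-1,0)$, $b\in C_0^\infty(-\frac14,\frac14)$ and $\beta\in C_0^\infty((-1,1)^{n-2})$ with values in $[0,1]$. We require them to equal $1$ on $[-\frac34,-\frac14]$, $[-\frac18,\frac18]$ and $[-\frac12,\frac12]^{n-2}$ respectively. When $n=2$ the factor $\beta$ is omitted. Set
\begin{equation}\label{e3.2}
\varphi_j(x):=\phi(x_1)\,b\big(x_2-y_j(x_1)\big)\,\beta(x'),\qquad v_j:=(1,j,0).
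\end{equation}
By Lemma~\ref{le3.1}(i), the supports of the $\varphi_j$ are pairwise disjoint. Their union $E_0$ satisfies $|E_0|\le2^{n-3}N$. Since $y_j$ has slope $j$,
\begin{equation}\label{e3.3}
\varphi_j(x-tv_j)=\phi(x_1-t)\,b\big(x_2-y_j(x_1)\big)\,\beta(x').
\end{equation}
The only factor in \eqref{e3.3} that depends on $t$ is the same for all $j$. Packets moving in different directions therefore reach a given point simultaneously.

\section{Multilinear spectral multiplier theorems}\label{sec:theorems}

Throughout the rest of the paper, $n\ge2$ and $m\ge2$. Only one local property of the ball enters the proofs.

\begin{definition}\label{def4.1}
A bounded Borel function $F$ on $[0,\infty)^m$ has a \emph{balanced jump} at $a\in(0,\infty)^m$ if there are $\sigma\in\{-1,1\}^m$ and complex numbers $c_+\ne c_-$ such that, for every $h\in\RR^m$ with $\pm\,\sigma\cdot h>0$,
\[
F(a+\ve h')\to c_\pm\qquad\text{as }\ve\downarrow0\text{ and }h'\to h .
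\]
We then put $\kappa:=|c_+-c_-|/(2\pi)$.
\end{definition}

\begin{theorem}\label{th4.2}
Suppose that $F$ has a balanced jump. For every $\Lambda\ge1$ there exist a compact set $E\subset\RR^n$ and functions $f_l\in C_0^\infty(\RR^n)$ with $|f_l|\le\chi_E$ such that
\begin{equation}\label{e4.1}
\big|\{|T_F(f_1,\dots,f_m)|>\Lambda\}\big|>\Lambda|E| .
\end{equation}
In particular, $T_F$ does not map $L^{p_1}\times\dots\times L^{p_m}$ into $L^{r,\infty}$ for any exponents in $(0,\infty]$ satisfying \eqref{e1.2}.
\end{theorem}

For compactly supported $F$ and $f_l\in C(\TT^n)$, define
\[
S^F_R(f_1,\dots,f_m)(x):=\sum_{k_1,\dots,k_m\in\ZZ^n}F\Big(\frac{|k_1|}R,\dots,\frac{|k_m|}R\Big)\prod_{l=1}^m\widehat{f_l}(k_l)e^{ik_l\cdot x}.
\]

\begin{theorem}\label{th4.3}
Suppose that $F$ has compact support and a balanced jump. For every $(f_1,\dots,f_m)$ in a dense $G_\delta$ subset of $C(\TT^n)^m$ there are radii $R_s\to\infty$ such that $|S^F_{R_s}(f_1,\dots,f_m)|\to\infty$ almost everywhere.
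\end{theorem}

\begin{theorem}\label{th4.4}
Let $n=m=2$, let $F_\delta$ be as in \eqref{e1.4}, and let $p_1,p_2,r$ satisfy \eqref{e1.2} with $1\le r<\infty$. Write $\mathcal N(\delta)$ for the norm of $T_{F_\delta}$ from $L^{p_1}\times L^{p_2}$ to $L^r$. For all small $\delta>0$,
\begin{itemize}
\item[(i)] $\mathcal N(\delta)\ge c\,(\log(1/\delta))^{1-1/r}$, and
\item[(ii)] $\mathcal N(\delta)\le C\,(\log(1/\delta))^{1-1/r}$ if $2\le p_1,p_2\le4$.
\end{itemize}
\end{theorem}

Here are three kinds of symbols with a balanced jump.

\medskip
\noindent\textbf{1) The ball.} Take $a=m^{-1/2}(1,\dots,1)$, $\sigma=(1,\dots,1)$, $c_+=0$ and $c_-=1$. Thus Main Results~\ref{main1} and~\ref{main2} follow from Theorems~\ref{th4.2} and~\ref{th4.3}.

\medskip
\noindent\textbf{2) Multiradial domains.} Let $\mathcal D\subset\RR^{nm}$ be a nonempty bounded domain with $C^1$ boundary that is invariant under $O(n)^m$. Let $(a_1e_1,\dots,a_me_m)$ be a point at which $\sum|\xi_l|$ attains its maximum on $\overline{\mathcal D}$, where $a_l\ge0$ and $|e_l|=1$. The linear function $\sum e_l\cdot\xi_l$ attains its maximum at the same point, so $(e_1,\dots,e_m)$ is an outer normal there. If some $a_l$ vanished, then $e_l$ could be chosen arbitrarily, contradicting the uniqueness of the normal. Hence $F(\lambda)=\chi_{\mathcal D}(\lambda_1e_1,\dots,\lambda_me_m)$ has a balanced jump at $a$.

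\medskip
\noindent\textbf{3) Cones.} For $m=2$, the characteristic functions of $\{\lambda_1<\lambda_2\}$ and of $\{\lambda_1<\lambda_2\le1\}$ have a balanced jump at $(\frac12,\frac12)$, with $\sigma=(1,-1)$.

\section{Multiparameter estimates for spectral multipliers}\label{sec:estimates}

We first take the $m$-fold product of the construction in Section~\ref{sec:besicovitch}.

\begin{prop}\label{prop5.1}
For every $\Lambda\ge1$ there exist finitely many unit vectors $\omega_j\in\RR^n$, functions $\Phi_j\in C_0^\infty(\RR^n)$ and a compact set $A$ with the following properties.
\begin{itemize}
\item[(i)] We have $0\le\Phi_j\le1$, and the supports of the $\Phi_j$ are pairwise disjoint.
\item[(ii)] The set $E=\bigcup_j\supp\Phi_j$ is disjoint from $A$, and $|A|\ge\Lambda|E|>0$.
\item[(iii)] For every $z\in A$,
\[
\sum_{\jj}|H_\jj(z)|^2\ge\Lambda^2,\qquad\text{where }\ H_\jj(z):=\int_\RR\prod_{l=1}^m\Phi_{j_l}(z-t\omega_{j_l})\,\frac{dt}t .
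\]
\end{itemize}
\end{prop}

\begin{proof}
Apply Proposition~\ref{prop3.2}(i) with $400\Lambda$ in place of $\Lambda$, and with $J$ so large that $|A_0|\ge2^n\Lambda N$. Choose a compact set $A_1\subset A_0\times[-\frac12,\frac12]^{n-2}$ with $|A_1|\ge\Lambda|E_0|$. It is disjoint from $E_0$, because $x_1>2$ on $A_1$.

Let $x\in A_1$. There are $U(x_1,x_2)^m$ multi-indices $\jj$ such that $(x_1,x_2)\in P_{j_l}$ for every $l$. For each of them, \eqref{e3.3} gives
\begin{equation}\label{e5.1}
\int_\RR\prod_{l=1}^m\varphi_{j_l}(x-tv_{j_l})\,\frac{dt}t=\int_\RR\phi(x_1-t)^m\,\frac{dt}t\ge\frac1{4x_1}.
\end{equation}
Since $m\ge2$ and $U$ takes integer values, the $\ell^2$ norm in $\jj$ of the left-hand side of \eqref{e5.1} is at least
\[
\frac{U^{m/2}}{4x_1}\ge\frac U{4x_1}>\frac{400\Lambda}{192}>2\Lambda .
\]

It remains to normalize the velocities. For $\theta>0$ put $D_\theta x=(x_1,\theta x_2,x')$ and
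\[
\Phi_j:=\varphi_j\circ D_\theta^{-1},\qquad\omega_j:=\frac{D_\theta v_j}{|D_\theta v_j|},\qquad A:=D_\theta A_1 .
\]
Then (i) and (ii) hold. Moreover, $H_\jj(D_\theta x)$ is the left-hand side of \eqref{e5.1} with each $v_j$ replaced by $(1+\theta^2j^2)^{-1/2}v_j$. For $x\in A_1$ and small $\theta$, the integrands are supported in a fixed compact subset of $\{t>0\}$, and they converge uniformly as $\theta\to0$. So (iii) holds when $\theta$ is small enough.
\end{proof}

The next result is a version of Meyer's lemma with an independent direction in each factor. It covers integrals and lattice sums together. Let $F$ have a balanced jump at $a$, and let $\omega_j,\Phi_j,A$ be as above. For $\ve>0$ and $\xi=(\xi_1,\dots,\xi_m)\in\RR^{nm}$, put
\[
\Psi_{\jj,\ve}(z,\xi):=\frac{F\big(|\sigma_1a_1\omega_{j_1}+\ve\xi_1|,\dots,|\sigma_ma_m\omega_{j_m}+\ve\xi_m|\big)}{(2\pi)^{nm}}\prod_{l=1}^m\widehat{\Phi_{j_l}}(\xi_l)e^{iz\cdot\xi_l}.
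\]

\begin{prop}\label{prop5.2}
There is $\rho_0>0$ such that for all $\ve,\rho\in(0,\rho_0)$, all $z\in A$ and all translates $\Gamma_\jj$ of the lattice $\rho\ZZ^{nm}$,
\begin{align}
\sum_\jj\Big|\int_{\RR^{nm}}\Psi_{\jj,\ve}(z,\xi)\,d\xi\Big|^2&\ge(\kappa\Lambda/2)^2,\label{e5.2}\\
\sum_\jj\Big|\rho^{nm}\sum_{\xi\in\Gamma_\jj}\Psi_{\jj,\ve}(z,\xi)\Big|^2&\ge(\kappa\Lambda/2)^2 .\label{e5.3}
\end{align}
\end{prop}

\begin{proof}
The set $A$ is compact, and there are finitely many $\jj$. By Proposition~\ref{prop5.1}(iii), it is enough to prove the following claim. Along any sequence with $\ve\to0$, $\rho\to0$ and $z\to z_0\in A$, and with arbitrary translates $\Gamma_\jj$, the integral in \eqref{e5.2} and the Riemann sum in \eqref{e5.3} both tend to a number of modulus $\kappa|H_\jj(z_0)|$.

Put $\tau(\xi)=\sum_l\omega_{j_l}\cdot\xi_l$. For bounded $\xi_l$,
\[
|\sigma_la_l\omega_{j_l}+\ve\xi_l|=a_l+\ve\big(\sigma_l\,\omega_{j_l}\cdot\xi_l+O(\ve)\big).
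\]
Suppose that $\tau(\xi)\ne0$ and $\xi^*\to\xi$. By Definition~\ref{def4.1},
\begin{equation}\label{e5.4}
\Psi_{\jj,\ve}(z,\xi^*)\to\frac{(c_++c_-)+(c_+-c_-)\sgn\tau(\xi)}{2\,(2\pi)^{nm}}\prod_{l=1}^m\widehat{\Phi_{j_l}}(\xi_l)e^{iz_0\cdot\xi_l}.
\end{equation}
For the integral we take $\xi^*=\xi$. The Riemann sum is the integral of a step function, and for it we take $\xi^*$ to be a point of $\Gamma_\jj$ nearest to $\xi$. In both cases the integrands are dominated by a multiple of $(1+|\xi|)^{-nm-1}$. Hence both quantities converge to the integral of the right-hand side of \eqref{e5.4}.

The integrals $\int_{1/R<|t|<R}e^{-it\tau}\,dt/t$ are uniformly bounded and tend to $-i\pi\sgn\tau$ as $R\to\infty$. By Fourier inversion, the common limit is therefore
\[
\frac{c_++c_-}2\prod_{l=1}^m\Phi_{j_l}(z_0)+\frac{i(c_+-c_-)}{2\pi}H_\jj(z_0).
\]
The first term vanishes, because $z_0\notin E$. This proves the claim.
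\end{proof}

The last estimate of this section is the one-parameter input for Theorem~\ref{th4.4}(ii). It is a single-scale form of Carbery's square function estimate \cite{Ca}. We include the proof, which follows C\'ordoba and Carbery, because we need the exact power of the logarithm.

\begin{prop}\label{prop5.3}
Let $n=2$, $\eta\in C_0^\infty(0,\infty)$ and $\zeta\in C_0^\infty(-1,1)$. For $\mu\in\ZZ$, let $W_\mu$ be the Fourier multiplier with symbol $\eta(|\xi|)\,\zeta(|\xi|^2/\delta-\mu)$, and put $G_\zeta f=(\sum_\mu|W_\mu f|^2)^{1/2}$. If $\delta$ is small in terms of $\eta$, and $2\le p\le4$, then
\[
\|G_\zeta f\|_p\le C\|\zeta\|_{C^2}\,(\log(1/\delta))^{1/2-1/p}\,\|f\|_p,
\]
with $C$ independent of $\zeta$ and $\delta$.
\end{prop}

\begin{proof}
We may assume that $\|\zeta\|_{C^2}=1$. The case $p=2$ follows from Plancherel's theorem, so by interpolation it suffices to treat $p=4$.

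Take a smooth partition of unity $\vartheta_Q(\xi)=\vartheta(\delta^{-1/2}(\xi-\xi_Q))$, with $\xi_Q\in\delta^{1/2}\ZZ^2$ and $\vartheta\in C_0^\infty(\RR^2)$. Put $f_Q=\vartheta_Q(D)f$. Only those $Q$ for which $\supp\vartheta_Q$ meets $\supp\eta(|\cdot|)$ contribute. Split them into a bounded number of families, each supported in a sector of opening $\pi/2$. From now on $Q$ runs over one family, and $\tilde f=\sum_Qf_Q$.

Fix $\mu$ and $\mu'$. Suppose that $\xi''=\xi+\xi'$, where $\xi$ and $\xi'$ lie in the sector and in the supports of the symbols of $W_\mu$ and $W_{\mu'}$ respectively. Then $|\xi''|\sim1$, and
\[
2\xi\cdot\xi''=|\xi''|^2+(\mu-\mu')\delta+O(\delta),\qquad|\xi|^2=\mu\delta+O(\delta).
\]
Thus $\xi''$ determines the component of $\xi$ along $\xi''$ up to $O(\delta)$. It also determines the modulus of the perpendicular component up to $O(\delta^{1/2})$. It follows that the Fourier supports of the products $W_\mu f_Q\cdot W_{\mu'}f_{Q'}$ have bounded overlap as $(Q,Q')$ varies. By Plancherel's theorem,
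\begin{equation}\label{e5.5}
\|G_\zeta\tilde f\|_4^4=\sum_{\mu,\mu'}\|W_\mu\tilde f\cdot W_{\mu'}\tilde f\|_2^2\le C\Big\|\sum_{\mu,Q}|W_\mu f_Q|^2\Big\|_2^2 .
\end{equation}

Now fix $Q$. Let $e=\xi_Q/|\xi_Q|$ and $V_Qu=\delta u_1e+\delta^{1/2}u_2e^\perp$. For $\xi=\xi_Q+V_Qu$ we have
\[
|\xi|^2/\delta=|\xi_Q|^2/\delta+2|\xi_Q|u_1+\delta u_1^2+u_2^2 .
\]
Multiply the symbols of the $W_\mu$ by a bump function at scale $\delta^{1/2}$ that equals $1$ on $\supp\vartheta_Q$. On its support, $|u_1|\le C\delta^{-1/2}$ and $|u_2|\le C$. The resulting functions therefore satisfy the hypotheses of Lemma~\ref{le2.3}, and
\[
\sum_\mu|W_\mu f_Q|^2\le C\,\Omega_{V_Q}*|f_Q|^2 .
\]
The same lemma with $V=\delta^{1/2}I$ gives $\|\sum_Q|f_Q|^2\|_2\le C\|f\|_4^2$.

The function $\Omega_{V_Q}$ is dominated by $C\sum_{s\ge0}4^{-s}|\mathcal R_s|^{-1}\chi_{\mathcal R_s}$, where $\mathcal R_s$ is a rectangle centred at the origin with sides $2^s\delta^{-1/2}$ and $2^s\delta^{-1}$. Hence, for $w\ge0$, C\'ordoba's theorem yields
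\[
\int\sum_{\mu,Q}|W_\mu f_Q|^2w\le C\int\Big(\sum_Q|f_Q|^2\Big)\sup_Q\big(\Omega_{V_Q}*w\big)\le C(\log(1/\delta))^{1/2}\|f\|_4^2\|w\|_2 .
\]
Take the supremum over $\|w\|_2=1$ and insert the result in \eqref{e5.5}.
\end{proof}

\section{Proofs of Theorems \ref{th4.2}, \ref{th4.3} and \ref{th4.4}}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{th4.2}]
Apply Propositions~\ref{prop5.1} and~\ref{prop5.2} with a large parameter $\Lambda_1$ in place of $\Lambda$, and fix $\ve\in(0,\rho_0)$. With $u_{l,j}$ as in Lemma~\ref{le2.1}, define
\[
g_{l,j}(x):=e^{i\sigma_la_l\omega_j\cdot x}\,\Phi_j(\ve x),\qquad f_l:=\sum_ju_{l,j}g_{l,j}.
\]
The supports of the $\Phi_j$ are disjoint, so $|f_l|\le\chi_{\ve^{-1}E}$. A change of variables in \eqref{e1.1} gives
\[
\big|T_F(g_{1,j_1},\dots,g_{m,j_m})(z/\ve)\big|=\Big|\int\Psi_{\jj,\ve}(z,\xi)\,d\xi\Big| .
\]
By \eqref{e5.2} and Lemma~\ref{le2.1}, there is $c>0$, depending only on $m$, such that
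\[
\mathbb P\big(|T_F(f_1,\dots,f_m)(x)|>c\kappa\Lambda_1\big)\ge\tfrac12\qquad\text{for all }x\in\ve^{-1}A .
\]
By Fubini's theorem, for some choice of the $u_{l,j}$ we have $|T_F(f_1,\dots,f_m)|>c\kappa\Lambda_1$ on a set of measure at least
\[
\tfrac12|\ve^{-1}A|\ge\tfrac12\Lambda_1|\ve^{-1}E| .
\]
For large $\Lambda_1$ this is \eqref{e4.1}, with $\ve^{-1}E$ in place of $E$.

If \eqref{e4.1} holds, then the $L^{r,\infty}$ quasinorm of $T_F(f_1,\dots,f_m)$ is at least $\Lambda^{1+1/r}|E|^{1/r}$, while $\prod_l\|f_l\|_{p_l}\le|E|^{1/r}$. This proves the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th4.3}]
For $s\in\mathbb N$, let $\mathcal G_s$ be the set of $(f_1,\dots,f_m)\in C(\TT^n)^m$ for which there is $R\ge s$ with
\begin{equation}\label{e6.1}
\big|\{|S_R^F(f_1,\dots,f_m)|\le s\}\big|<2^{-s}.
\end{equation}
Each $S_R^F$ is a finite sum, and so it maps $C(\TT^n)^m$ continuously into $C(\TT^n)$. If \eqref{e6.1} holds, then it still holds with the level $s$ slightly increased. Hence $\mathcal G_s$ is open. On $\bigcap_s\mathcal G_s$ the conclusion of the theorem follows from the Borel--Cantelli lemma. By Baire's theorem, it remains to show that $\mathcal G_s$ is dense.

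Fix $h_1,\dots,h_m\in C(\TT^n)$ and $\theta>0$, and let $\Lambda$ be large. Take $\omega_j,\Phi_j,E,A$ and $\rho_0$ from Propositions~\ref{prop5.1} and~\ref{prop5.2}. Lemma~\ref{le2.2} provides finitely many disjoint sets $x_\gamma+\rho_\gamma(E\cup A)$, with $\rho_\gamma<\rho_0$, that cover all but a proportion $1/\Lambda$ of $(0,2\pi)^n$. Since $|E|\le|A|/\Lambda$, the set
\[
A^*:=\bigcup_\gamma(x_\gamma+\rho_\gamma A)
\]
has normalized measure at least $1-2/\Lambda$.

Choose $R\ge s$ so large that $\ve_\gamma:=1/(R\rho_\gamma)<\rho_0$ for every $\gamma$. Put $b_{l,j}=R\sigma_la_l\omega_j$, and let $g^\gamma_{l,j}$ be the periodic extension from $(0,2\pi)^n$ of the function
\[
x\mapsto e^{ib_{l,j}\cdot x}\,\Phi_j\big((x-x_\gamma)/\rho_\gamma\big).
\]
Let $x=x_\gamma+\rho_\gamma z$ and $k\in\ZZ^n$, and write $\xi=\rho_\gamma(k-b_{l,j})$. Then
\[
\widehat{g^\gamma_{l,j}}(k)\,e^{ik\cdot x}=(2\pi)^{-n}\rho_\gamma^n\,e^{ib_{l,j}\cdot x}\,\widehat{\Phi_j}(\xi)e^{iz\cdot\xi},\qquad\frac{|k|}R=|\sigma_la_l\omega_j+\ve_\gamma\xi| .
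\]
Consequently
\[
\big|S^F_R(g^\gamma_{1,j_1},\dots,g^\gamma_{m,j_m})(x)\big|=\Big|\rho_\gamma^{nm}\sum_{\xi\in\Gamma_\jj}\Psi_{\jj,\ve_\gamma}(z,\xi)\Big|,
\]
where $\Gamma_\jj$ is a translate of $\rho_\gamma\ZZ^{nm}$. By \eqref{e5.3}, the $\ell^2$ norm in $\jj$ of these numbers is at least $\kappa\Lambda/2$ whenever $z\in A$.

Now set
\[
f_l:=h_l+\theta\sum_{\gamma,j}u_{l,\gamma,j}\,g^\gamma_{l,j},
\]
where the $u_{l,\gamma,j}$ are independent and uniformly distributed on $[-1,1]$. For fixed $l$ the functions $g^\gamma_{l,j}$ have disjoint supports, so $\|f_l-h_l\|_\infty\le\theta$. At each $x\in A^*$ we apply Lemma~\ref{le2.1}, with the pairs $(\gamma,j)$ as indices. Keeping only the terms in which every $\gamma$ is the one determined by $x$, we see that $\Sigma\ge\theta^m\kappa\Lambda/2$. Therefore
\[
\mathbb E\,\big|\{|S_R^F(f_1,\dots,f_m)|\le s\}\big|\le\frac2\Lambda+C\Big(\frac s{\theta^m\kappa\Lambda}\Big)^{1/m}.
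\]
The right-hand side is less than $2^{-s}$ when $\Lambda$ is large. Some choice of the $u_{l,\gamma,j}$ then gives \eqref{e6.1}, and so $\mathcal G_s$ is dense.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th4.4}]
Put $\psi_0=\widehat\psi/(2\pi)$, so that
\begin{equation}\label{e6.2}
\psi(u)=\int_\RR\psi_0(t)e^{itu}\,dt .
\end{equation}

\noindent\textbf{The lower bound.} The Fourier transform of $\psi_0*\phi^2$ is $\psi(-\tau)\widehat{\phi^2}(\tau)$. It has compact support, and it is not identically zero because $\widehat{\phi^2}$ is a nonzero entire function. Thus $\psi_0*\phi^2$ is real analytic and nonzero. Fix an interval $I\subset[\frac54,\frac32]$ on which $|\psi_0*\phi^2|\ge c$.

Use the lines of Proposition~\ref{prop3.2}(ii) with $K=\lfloor\frac1{24}\log_2(1/\delta)\rfloor$, so that $N\le\delta^{-1/24}$. With $\varphi_j$ and $v_j=(1,j)$ as in \eqref{e3.2}, define
\[
V:=2^{-1/2}\operatorname{diag}(\delta,\delta^{2/3}),\qquad\alpha_j:=2^{-1/2}\big(\sqrt{1-\delta^{2/3}j^2},\,\delta^{1/3}j\big),
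\]
and $g_j(x):=e^{i\alpha_j\cdot x}\varphi_j(Vx)$. Then $|\alpha_j|^2=1/2$, and for all $\xi\in\RR^2$,
\[
|\alpha_j+V\xi|^2=\tfrac12+\delta\,v_j\cdot\xi+O\big(\delta^{4/3}N^2(1+|\xi|)^2\big).
\]
Since $\eta$ and $\psi$ are bounded and Lipschitz, it follows that
\begin{align*}
F_\delta\big(|\alpha_j+V\xi|,|\alpha_{j'}+V\xi'|\big)
={}&\eta(2^{-1/2})^2\,\psi(-v_j\cdot\xi-v_{j'}\cdot\xi')\\
&+O\big(\delta^{1/3}N^2(1+|\xi|^2+|\xi'|^2)\big).
\end{align*}
Writing $\xi=(\xi^1,\xi^2)$, we have $|\widehat{\varphi_j}(\xi)|=|\widehat\phi(\xi^1+j\xi^2)|\,|\widehat b(\xi^2)|$. Hence $\int|\widehat{\varphi_j}|\le C$ and $\int|\xi|^2|\widehat{\varphi_j}|\le CN^2$. The error term therefore contributes $O(\delta^{1/3}N^4)=O(\delta^{1/6})$ to $T_{F_\delta}(g_j,g_{j'})$, uniformly in the point.

By \eqref{e6.2} and \eqref{e3.3}, the main term at the point $V^{-1}x$ has modulus
\[
\big|\eta(2^{-1/2})^2\,(\psi_0*\phi^2)(x_1)\big|\,b\big(x_2-y_j(x_1)\big)\,b\big(x_2-y_{j'}(x_1)\big).
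\]
This is at least $c$ when $x_1\in I$ and $x\in P_j\cap P_{j'}$. So, for small $\delta$,
\[
\sum_{j,j'}\big|T_{F_\delta}(g_j,g_{j'})(V^{-1}x)\big|^2\ge c\,U(x)^2,\qquad x\in I\times\RR .
\]
By Lemma~\ref{le2.1} and Fubini's theorem, there are $u_{l,j}\in[-1,1]$ such that the functions $f_l=\sum_ju_{l,j}g_j$ satisfy
\[
\|T_{F_\delta}(f_1,f_2)\|_r\ge c\,(\det V)^{-1/r}\,\|U\|_{L^r(I\times\RR)}.
\]
H\"older's inequality and Proposition~\ref{prop3.2}(ii) give
\[
\|U\|_{L^r(I\times\RR)}\ge cN(N/K)^{1/r-1}=cN^{1/r}K^{1-1/r}.
\]
On the other hand, $\|f_1\|_{p_1}\|f_2\|_{p_2}\le(N/\det V)^{1/r}$. This proves (i).

\medskip
\noindent\textbf{The upper bound.} As in \cite[Lemma~5.1]{CDLWY}, we cut both spectra into short intervals. For bilinear Bochner--Riesz means, a reduction to square functions of this kind appears in \cite{JLV}.

Choose $\zeta\in C_0^\infty(-1,1)$ with $\sum_\mu\zeta(u-\mu)=1$. The product
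\[
F_\delta(\lambda_1,\lambda_2)\,\zeta(\lambda_1^2/\delta-\mu)\,\zeta(\lambda_2^2/\delta-\mu')
\]
vanishes unless $|\mu+\mu'-1/\delta|\le C$. Let $\Pi$ be the set of pairs $(\mu,\mu')$ satisfying this inequality. Put $\zeta_t(u)=\zeta(u)e^{-itu}$, and let $W_\mu^t$ be the operators of Proposition~\ref{prop5.3} built from $\zeta_t$. By \eqref{e6.2},
\[
T_{F_\delta}(f_1,f_2)=\int_\RR\psi_0(t)\sum_{(\mu,\mu')\in\Pi}e^{it(1/\delta-\mu-\mu')}\,W^t_\mu f_1\cdot W^t_{\mu'}f_2\,dt .
\]
Each row and each column of $\Pi$ has boundedly many elements. By the Cauchy--Schwarz inequality,
\[
|T_{F_\delta}(f_1,f_2)|\le C\int_\RR|\psi_0(t)|\,G_{\zeta_t}f_1\cdot G_{\zeta_t}f_2\,dt .
\]
We have $\|\zeta_t\|_{C^2}\le C(1+|t|)^2$, and $\psi_0$ decreases rapidly. Thus (ii) follows from the inequalities of Minkowski and H\"older together with Proposition~\ref{prop5.3}, since $(\frac12-\frac1{p_1})+(\frac12-\frac1{p_2})=1-\frac1r$.
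\end{proof}

\section{Applications}\label{sec:applications}

We close with two consequences for Fourier series in dimension $n\ge2$.

\subsection{Squares of Fourier series}
The divergence in Main Result~\ref{main2} already occurs when a series is multiplied by itself.

\begin{prop}
There exist $h\in C(\TT^n)$ and radii $R_s\to\infty$ such that $|S_{R_s}(h,h)|\to\infty$ almost everywhere.
\end{prop}

\begin{proof}
Take $f$, $g$ and $R_s$ from Main Result~\ref{main2}, and put $h_u=f+ug$ for $u\in[-1,1]$. The form \eqref{e1.3} is symmetric, so
\[
S_R(h_u,h_u)=S_R(f,f)+2uS_R(f,g)+u^2S_R(g,g).
\]
In $L^2([-1,1])$ the function $u$ is orthogonal to $1$ and to $u^2$. At each point of $\TT^n$, the $L^2(du)$ norm of this polynomial is therefore at least $c|S_R(f,g)|$. By \eqref{e2.1} and dominated convergence, $|S_{R_s}(h_u,h_u)|\to\infty$ in measure on $[-1,1]\times\TT^n$. Pass to a subsequence that tends to infinity almost everywhere, and choose $u$ by Fubini's theorem.
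\end{proof}

\subsection{Paraproducts with sharp cutoffs}
Consider the sums
\[
\mathcal P_R(f,g)(x):=\sum_{|k|<|k'|\le R}\widehat f(k)\,\widehat g(k')\,e^{i(k+k')\cdot x},
\]
which integrate the spherical partial sums of $f$ against the increments of those of $g$. Their analogue on $\RR^n$ is the operator $\mathcal P=T_F$, where $F$ is the characteristic function of $\{\lambda_1<\lambda_2\}$.

\begin{prop}
The operator $\mathcal P$ does not map $L^{p_1}\times L^{p_2}$ into $L^{r,\infty}$ for any exponents satisfying \eqref{e1.2}. For a residual set of pairs $(f,g)\in C(\TT^n)\times C(\TT^n)$, the sums $|\mathcal P_R(f,g)|$ tend to infinity almost everywhere along a sequence of radii.
\end{prop}

\begin{proof}
Apply Theorems~\ref{th4.2} and~\ref{th4.3} to the two symbols in the third example of Section~\ref{sec:theorems}.
\end{proof}

\end{document}
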